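\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Localization for the XXZ chain in a weak random field]{Ground state localization for the XXZ spin chain\\ in an arbitrarily weak random field}
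\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the XXZ quantum spin chain with anisotropy $\Delta\ge0$, which includes the Heisenberg antiferromagnet, in an i.i.d.\ random field with a smooth positive density, for example a Gaussian field. For every strength of the disorder, however small, and almost every value of the mean field, we prove that all ground state correlations decay exponentially, uniformly in the volume. We also obtain an area law and exponentially small spin stiffness. Thus, at zero temperature and positive density, one-dimensional Anderson localization survives a nearest-neighbor repulsion of any strength.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The disordered XY chain is the best understood example of localization in a quantum many-body system. The Jordan-Wigner transform \cite{LSM} turns it into free fermions, to which the theory of one-dimensional random operators applies. For the isotropic chain in a random field this has led to exponential decay of ground state correlations \cite{KlPe}, a zero-velocity Lieb-Robinson bound \cite{HSS} and an area law; see the review \cite{ANSS}, and \cite{SW} for a continuum analogue. Chapman and Stolz \cite{CS} proved dynamical localization, at non-zero energy, for the block operators which arise from the anisotropic chain. A special feature of dimension one is that these results hold at \emph{arbitrarily weak} disorder.

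The question behind such work is how much of it survives when the particles interact. The basic test case is the XXZ chain, whose anisotropy $\Delta$ is a nearest-neighbor interaction between the fermions, repulsive for $\Delta>0$. For the ground state there is a long-standing prediction, due to Apel and Rice \cite{AR}, Giamarchi and Schulz \cite{GS}, and Doty and Fisher \cite{DF}. With repulsive interaction, any amount of disorder should turn the Luttinger liquid into an insulator. With sufficiently strong attraction (for $-1<\Delta<-1/2$ at zero magnetization), the liquid should withstand weak disorder. So localization at weak disorder is not expected to follow from one-dimensionality alone.

The rigorous results for interacting chains concern other regimes. For the ferromagnetic XXZ chain in the Ising phase, whose ground state is the vacuum, localization is known in the droplet spectrum \cite{BW,EKS} and in fixed energy intervals \cite{EK}. These are states of zero density. At positive density, Mastropietro \cite{Ma} proved ground state localization for weakly interacting fermions in a strong quasi-periodic potential. At strong disorder there are the works of Imbrie \cite{Im}, under an assumption on level statistics, and of De Roeck, Giacomin, Huveneers and Prosniak \cite{DGHP}. To our knowledge, localization has not been proved for any interacting chain at positive density in the regime where the disorder is small compared with both the hopping and the interaction. We prove it here for the XXZ chain with any $\Delta\ge0$.

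Transfer matrices and F\"urstenberg's theorem are not available. We start instead from rare regions of high potential, which nearly cut the chain. For free particles such barriers were used by Simon and Spencer \cite{SS}. A barrier with transmission $\eps$ has probability about $\eps^\alpha$, and at weak disorder $\alpha$ is far too large for a multiscale analysis. However, many barriers in series, separated by long typical intervals, form a new barrier. The freedom to choose their positions lowers $\alpha$, provided that the long intervals do not amplify the transmission. This competition is familiar from the physics of weak links \cite{KF,AKPR,PPS}. We show that repulsion rules out amplification, and then drive $\alpha$ to zero by iteration. The key inequalities come from exchanging clusters between two copies of the world-line representation. This device is a version of Sheffield's cluster swapping \cite{Sh}, and it is related to the known monotonicity of the six-vertex height function, see e.g.\ \cite{DKMO}.

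\section{The XXZ chain, the associated lattice gas, and the main result}\label{sec:main}

For a finite interval $\Lambda\subset\Z$, the XXZ chain is given by
\begin{equation}\label{eq:XXZ}
H^{\rm XXZ}_\Lambda=\sum_{j,j+1\in\Lambda}\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta\sigma_j^z\sigma_{j+1}^z\big)+\sum_{j\in\Lambda}(\nu_j-h)\sigma_j^z
\end{equation}
on $\bigotimes_{j\in\Lambda}\C^2$. Here $h\in\R$ is a uniform field. We assume that
\begin{equation}\label{eq:ass}
\begin{array}{c}
(\nu_j)_{j\in\Z}\ \text{are i.i.d.\ with a density } p\in C^1(\R),\quad p>0,\quad p'\in L^1(\R),\\[2pt]
\text{and } \E|\nu_0|^{\kappa_0}<\infty\ \text{for some }\kappa_0>0.
\end{array}
\end{equation}
This condition is invariant under rescaling of the $\nu_j$. It holds for Gaussian and Cauchy fields of any width.

Set $n_j=\frac12(1+\sigma^z_j)$, $b_j=\frac{(-1)^j}{2}(\sigma^x_j-i\sigma^y_j)$, $U=2\Delta$ and $\mu=h+2\Delta$. Up to a constant, $\frac12H^{\rm XXZ}_\Lambda$ is the sum of the lattice gas Hamiltonian
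\begin{equation}\label{eq:H}
H_\Lambda=\sum_{x,x+1\in\Lambda}\big(-b_x^*b_{x+1}-b_{x+1}^*b_x+Un_xn_{x+1}\big)+\sum_{x\in\Lambda}(\nu_x-\mu)n_x
\end{equation}
and the boundary fields $\Delta n_{\min\Lambda}$ and $\Delta n_{\max\Lambda}$. Under the Jordan-Wigner transform, \eqref{eq:H} becomes the Anderson model for spinless fermions with interaction $U$ and chemical potential $\mu$.

The ground state of \eqref{eq:XXZ} is almost surely unique, by Lemma~\ref{lem:wegner} below. We denote it by $\ip{\cdot}_\Lambda$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Delta\ge0$, assume \eqref{eq:ass}, and let $\zeta\in(0,1)$. For all $h$ outside a closed set of Lebesgue measure zero there are $\gamma>0$ and $C<\infty$ with the following property. For every $x\in\Z$ and $\ell\ge1$, with probability at least $1-Ce^{-\ell^\zeta}$,
\begin{equation}\label{eq:main}
|\ip{XX'}_\Lambda-\ip{X}_\Lambda\ip{X'}_\Lambda|\le Ce^{-\gamma\ell}\,\|X\|\,\|X'\|
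\end{equation}
holds for all finite intervals $\Lambda$ and all observables $X$ and $X'$ supported in $\Lambda\cap(-\infty,x]$ and $\Lambda\cap[x+\ell,\infty)$, respectively.
\end{thm}

We add three remarks. First, the proof gives the stronger bound
\begin{equation}\label{eq:trace}
\|\rho_{-+}-\rho_-\otimes\rho_+\|_1\le Ce^{-\gamma\ell},
\end{equation}
where $\rho_-$, $\rho_+$ and $\rho_{-+}$ are the reduced ground states on the two half-lines and on their union. By the Borel-Cantelli lemma the decay is almost surely exponential. The fermionic two-point function is covered too, since it is bounded in modulus by $\ip{b_x^*b_y}_\Lambda$.

Second, the decay is not due to a spectral gap or to a trivial ground state. Lemma~\ref{lem:levels} shows that the ground state of a long chain undergoes many level crossings in every interval of values of $h$.

Third, the theorem concerns zero temperature, it uses the unbounded support of $p$, and it does not identify the exceptional values of $h$. We return to these points in Section~\ref{sec:disc}.

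The paper is organized as follows. Section~\ref{sec:lines} derives correlation inequalities and a many-body Wegner estimate from the world-line representation. Section~\ref{sec:barriers} defines barriers and shows that their strengths multiply. Section~\ref{sec:trans} contains the central estimate, which says that a long interval amplifies transmission by at most a power of the logarithm of its length. Section~\ref{sec:loc} combines these results to prove Theorem~\ref{thm:main}. Section~\ref{sec:disc} gives the area law and the bound on the stiffness. Throughout, $U\ge0$, and $C$ and $c$ denote positive constants which may change from line to line.

\section{World lines and their basic properties}\label{sec:lines}

In this section $H=H_{[1,L]}$. It conserves the particle number. By the Perron-Frobenius theorem, its lowest eigenvalue $E_N$ in the $N$-particle sector is simple, with a strictly positive normalized eigenvector $\Omega_N$. We write $\gap H$ for the difference of the two lowest eigenvalues, counted with multiplicity.

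\subsection{Words and paths}
A \emph{letter} is an operator $O\in\{b_x,b_x^*,n_x\}$ together with a time $t\in\R$. It stands for $e^{tH}Oe^{-tH}$. A \emph{word} $w$ is a finite set of letters, with distinct times at each site, and $[w]$ is their product with later times to the left. We write $\#w$ for the number of letters, $|w|$ for the diameter of the set of times, and $ww'$ for the union of two words. The word $w+t$ is $w$ shifted in time, and $\bar w$ is obtained by reversing all times and taking adjoints. The \emph{charge} $q(w)$ is the number of letters $b^*$ minus the number of letters $b$. With $q=q(w)$, put
\[
\ip{w}_N=\ip{\Omega_{N+q},[w]\Omega_N}\ge0.
\]
Then
\begin{equation}\label{eq:shift}
\ip{w+t}_N=e^{t(E_{N+q}-E_N)}\ip{w}_N,\qquad \ip{\bar w}_{N+q}=\ip{w}_N .
\end{equation}
A change of $\mu$ by $\delta$ multiplies a letter $b$ or $b^*$ at time $t$ by $e^{\pm\delta t}$. It therefore multiplies $\ip{w}_N$ by a factor which does not depend on $N$.

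Let $\mathcal V$ be the diagonal part of $H$, and let $\eta,\eta'$ be particle configurations. The Dyson expansion in the hopping terms expresses $\ip{\eta',e^{-SH}[w]e^{-SH}\eta}$ as the total weight of paths $n(t)$, $|t|\le S$, from $\eta$ to $\eta'$. Along a path, particles jump to empty neighboring sites. A letter $b^*$ creates a particle, a letter $b$ removes one, and a letter $n$ requires one to be present. The weight has density $\exp(-\int\mathcal V(n(t))dt)$ with respect to Lebesgue measure on the jump times. As $S\to\infty$,
\begin{equation}\label{eq:limit}
\ip{\eta',e^{-SH}[w]e^{-SH}\eta}=(1+o(1))\,\Omega_{N+q}(\eta')\,\Omega_N(\eta)\,e^{-S(E_N+E_{N+q})}\ip{w}_N .
\end{equation}

The \emph{heights} of a path are
\[
\phi_x(t)=\phi_0(t)+\sum_{y\le x}n_y(t),\qquad 0\le x\le L.
\]
Here $\phi_0$ decreases by one at each letter $b^*$ and increases by one at each letter $b$, except that letters at the site $L$ leave it unchanged. Its initial value can be chosen freely. Thus a letter at the site $1$ changes only $\phi_0$, and a letter at the site $L$ changes only $\phi_L$.

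\subsection{Clusters}
Take two paths $n,n'$, and put $d=n-n'$ and $u=\phi-\phi'$, so that $d_x=u_x-u_{x-1}$. A \emph{segment} is a maximal time interval, at some site $x$, on which $d_x$ has a constant non-zero value. A jump of either path is almost surely an endpoint of exactly one segment at each of the two sites involved. We join these two segments. We also place Poisson \emph{marks} of intensity $U$ on the bond $(x,x+1)$ during the times when $d_xd_{x+1}=-1$, and join the two segments next to each mark. This is where $U\ge0$ is needed. The connected components are called \emph{clusters}.

To \emph{flip} a cluster is to exchange $n$ and $n'$ on it. The result is again a pair of paths, in which the jumps and the letters $b,b^*$ at the endpoints of the flipped segments have passed to the other path. Flips preserve the weight. Indeed, a marked pair has density
\[
U^{\#\text{marks}}\exp\Big(-\int\Big[\mathcal V(n)+\mathcal V(n')+U\sum_x1_{\{d_xd_{x+1}=-1\}}\Big]dt\Big),
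\]
and the integrand depends only on $n+n'$, because
\[
n_xn_{x+1}+n'_xn'_{x+1}+1_{\{d_xd_{x+1}=-1\}}=\tfrac12(n_x+n_x')(n_{x+1}+n'_{x+1})+\tfrac12|d_xd_{x+1}|.
\]
This gives the following \emph{switching principle}. Divide the data prescribed for the two paths (letters and boundary conditions) into two groups, and suppose that no cluster can touch both groups. Then flipping all clusters which touch the second group is a weight-preserving injection, and it exchanges the second group of data between the paths.

To check the hypothesis we use the \emph{level} $\frac12(u_{x-1}+u_x)\in\Z+\frac12$ of a segment at $x$. Joined segments at $x$ and $x+1$ have the same level. For either they coexist and have opposite signs, so that $u_{x-1}=u_{x+1}$, or one follows the other and both have level $\frac12(u_{x-1}+u_{x+1})$. Hence \emph{the level is constant on each cluster}, except that it may change at the time of a letter at an interior site, on the sites to the left of that letter. A segment which begins or ends at a letter at the site $1$ has a level between the values of $u_0$ before and after the letter. The same holds for the site $L$ and $u_L$.

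\subsection{Correlation inequalities}
A \emph{step word} of charge $q$ consists of $|q|$ letters, all equal to $b^*$ or all equal to $b$. It is a left or a right step word if all its letters are at the site $1$ or at the site $L$, respectively.

\begin{lemma}\label{lem:ineq}
\begin{itemize}
\item[(i)] The sequence $E_N$ is convex.
\item[(ii)] If $w$ is a left step word of charge $q$ and $w'$ a right step word of charge $-q$, then
\[\ip{ww'}_N\le\ip{w}_N\ip{w'}_{N+q}.\]
\item[(iii)] If $w$ is a left or right step word of charge $q\ne0$ with positive times, then
\[\ip{w}_N^2\le\ip{w\bar w}_{N+q}-\ip{w\bar w}_N.\]
\end{itemize}
\end{lemma}

For $U=0$ and $q=1$ there is equality in (iii): both sides are the contribution of the last occupied orbital.

\begin{proof}
In each case we apply the switching principle on $[-S,S]$ and then use \eqref{eq:limit}.

(i) Let one path begin and end in a configuration with $N+1$ particles, and the other in a configuration obtained from it by removing two particles. With $u_0=0$, the two discrepancies have levels $\frac12$ and $\frac32$, both at time $-S$ and at time $S$. Switching those of level $\frac32$ gives two paths with $N$ particles. Hence $E_{N+1}+E_{N-1}\ge2E_N$.

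For (ii) and (iii) let $q>0$. For $q<0$ all signs and inclusions are reversed. Fix configurations $\eta\subset\eta'$ with $N$ and $N+q$ particles.

(ii) Let the first path go from $\eta$ to $\eta$ and carry $ww'$. Let the second go from $\eta'$ to $\eta'$ with no letters. Normalize the heights so that $u_0$ goes from $q$ to $0$. Then $u_L$ goes from $0$ to $-q$. Levels are positive at the initial time and at $w$, and negative at the final time and at $w'$. Switching the last two gives a path from $\eta$ to $\eta'$ with $w$, and a path from $\eta'$ to $\eta$ with $w'$.

(iii) By symmetry we may take a left step word. Let $\mathcal P$ be the set of marked pairs in which the first path goes from $\eta'$ to $\eta'$ with $w\bar w$, and the second from $\eta$ to $\eta$ with no letters. We construct two injections into $\mathcal P$.

First take a path from $\eta$ to $\eta$ with $w\bar w$, and a path from $\eta'$ to $\eta'$ with no letters. If $u_0=0$ initially, levels are positive at the letters and negative at the times $\pm S$. Switch the initial and final configurations. In the image, no cluster joins the letters to the times $\pm S$.

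Next take a path from $\eta'$ to $\eta$ with $\bar w$, and a path from $\eta$ to $\eta'$ with $w$. If $u_L=0$, then $u_0$ goes from $-q$ to $0$ and on to $q$. Levels are negative at the initial time and at $\bar w$, and positive at $w$ and at the final time. Switch the last two. In the image, no cluster joins the initial time to the final time.

The two images are disjoint. Indeed, if the clusters touching the initial time touch no letter, then the sum of $d_x$ over them equals $q$ at all times, so they reach the final time. Adding the two weights gives (iii).
\end{proof}

Now let $n,n'$ be independent paths without letters, with the same normalized law, and let $\phi_0=\phi_0'=0$. For a cluster $\cC$ put $u^\cC_x(t)=\sum_{y\le x}d_y(t)1_\cC(y,t)$. As above, $\frac12(u^\cC_{x-1}+u^\cC_x)$ is constant on $\cC$. At a leftmost point of $\cC$ it equals $\pm\frac12$. Hence
\[
u=\sum_\cC\varsigma_\cC\,\chi_\cC,\qquad \varsigma_\cC=\pm1,\quad \chi_\cC(x,t)\in\{0,1\},
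\]
where $\chi_\cC(x-1,t)+\chi_\cC(x,t)=1$ for $(x,t)\in\cC$. A flip of $\cC$ only changes $\varsigma_\cC$. For paths with fixed initial and final configurations, the signs are thus independent and uniform given the rest. It follows that
\begin{equation}\label{eq:cov}
\Cov(\phi_x(t),\phi_y(t'))=\tfrac12\,\mathbf E\sum_\cC\chi_\cC(x,t)\chi_\cC(y,t'),
\end{equation}
where $\mathbf E$ and $\mathbf P$ refer to the marked pair. If $f$ and $f'$ depend on the path in two space-time regions, then
\begin{equation}\label{eq:conn}
|\Cov(f,f')|\le2\|f\|_\infty\|f'\|_\infty\,\mathbf P(\text{some cluster meets both regions}).
\end{equation}
To see this, write the covariance as $\frac12\mathbf E[(f(n)-f(n'))(f'(n)-f'(n'))]$. When no cluster meets both regions, flipping those which meet the first one changes the sign of the integrand.

\subsection{A Wegner estimate}
Call a law of the potential \emph{$\kappa$-regular} if
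\[|\E F(\nu+y)-\E F(\nu)|\le\kappa\|y\|_1\|F\|_\infty\]
for all bounded measurable $F$ and all $y\in\R^L$. The law \eqref{eq:ass} is $\|p'\|_1$-regular. This remains true if deterministic fields are added.

\begin{lemma}[Wegner Estimate]\label{lem:wegner}
Let the law of the potential be $\kappa$-regular.
\begin{itemize}
\item[(i)] $\PP(\gap H\le\delta)\le16\kappa L^4\delta$. The same holds for the restriction of $H$ to any given sector.
\item[(ii)] For $\Phi=\sum_{x\le k}\phi_x$, the covariance in the ground state satisfies
\[\E\int_\R\Cov(\Phi(0),\Phi(t))\,dt\le\kappa k^4.\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $G(y)$ be the expectation of $\Phi$ in a Gibbs state or in the ground state of $H-y\Phi$. It is non-decreasing and bounded by $k^2$. Subtracting $y\Phi$ shifts the potential by a vector of $\ell^1$-norm at most $k^2y$. So $\E[G(y)-G(0)]\le\kappa k^4y$, and $\E G'(0)\le\kappa k^4$ by Fatou's lemma. For a simple ground state, $G'(0)$ is the integral in (ii). Thus (ii) follows once (i) is known.

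For (i) take $k=L$ and the Gibbs state $\rho$ at $\beta=1/\delta$, in the whole space or in the sector. It is represented by $\beta$-periodic paths, and
\[
\beta G'(0)=\tfrac12\mathbf E X^2,\qquad X=\sum_\cC\varsigma_\cC a_\cC,\quad a_\cC=\int_0^\beta\sum_x\chi_\cC(x,t)\,dt.
\]
Call $\cC$ \emph{long} if it meets all times. Then $a_\cC\ge\beta$. If no cluster is long, flip each cluster between time $0$ and a time which it misses. This maps the pair injectively to a single marked path of period $2\beta$. Hence $\mathbf P(\text{no long cluster})\le\tr\rho^2$. If the gap is at most $\delta$, then $\tr\rho^2\le\|\rho\|\le e/(e+1)<\frac34$.

We claim that $X^2$ has conditional expectation at least $\beta^2/2$ when there is a long cluster. Then $G'(0)\ge\beta/16$ whenever the gap is at most $\delta$, and (i) follows from Markov's inequality.

In the whole space all signs are independent and the claim is clear. In a sector, the signs of the clusters with $\chi_\cC(L,\cdot)=1$ are conditioned to sum to zero. If there are no such clusters, we argue as before. Otherwise there are two of them, $\cC_1$ and $\cC_2$, and both are long. Each of $\chi_{\cC_1},\chi_{\cC_2}$ is constant along the other cluster. Say that at some time the leftmost point of their union is in $\cC_1$. Then $\chi_{\cC_2}=0$ along $\cC_1$. So the rightmost point is in $\cC_2$, and $\chi_{\cC_1}=1$ along $\cC_2$. Hence $\chi_{\cC_1}\ge\chi_{\cC_2}$, and the two differ somewhere at every time, so that $a_{\cC_1}-a_{\cC_2}\ge\beta$. The two signs differ with probability at least $\frac12$, and then exchanging them changes $X$ by at least $2\beta$. This proves the claim.
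\end{proof}

\section{Barriers}\label{sec:barriers}

In this section times lie on the circle $\R/\beta\Z$, and $|w|$ is the length of the shortest arc containing the times of $w$. Put $\Tr_\Lambda(w)=\tr(e^{-\beta H_\Lambda}[w])$, with times represented in $[0,\beta)$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
|\Tr_\Lambda(w)|\le\Tr_\Lambda(\emptyset).
\end{equation}
This remains true for any self-adjoint Hamiltonian and any letters of norm at most one.

Let $A,B,A'$ be consecutive intervals. Expand in the two bonds at the ends of $B$ and trace out $B$. For any insertions $X$ in $A\cup A'$ this gives
\[
\Tr_{ABA'}(X)=\int Z_B(dw,dw')\,\Tr_{A\sqcup A'}(Xww').
\]
Here $\sqcup$ denotes uncoupled chains, and $w,w'$ are words at the last site of $A$ and the first site of $A'$. The signed measure $Z_B$ depends only on $B$. Its density is $\Tr_B$ of the adjoint letters, placed at the same times at the end sites of $B$, with a factor $-U$ for each letter $n$.

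Measures on pairs $Y=(w,w')$ form a commutative Banach algebra, with the convolution $*$ induced by the union of words and the norm $\|Z\|=\int|Z|(dY)e^{\#Y}$. (Coinciding times from different factors will always have measure zero.) Let $Z_B^-$ and $Z_B^+$ be the restrictions of $Z_B$ to $w'=\emptyset$ and to $w=\emptyset$. Let $\omega_B$ be the restriction of $\log_*Z_B$, defined order by order in $\#Y$, to pairs of non-empty words. It is invariant under time translations, and
\begin{equation}\label{eq:fact}
\Tr_B(\emptyset)\,Z_B=Z_B^-*Z_B^+*\exp_*\omega_B .
\end{equation}
So $B$ acts like two separate copies of itself, one attached to each side, together with a retarded interaction $\omega_B$ between the two sides.

\begin{defn}
The interval $B$, with its potential, is an \emph{$(\eps,g)$-barrier} if
\[
\int|\omega_B|(dY)\,e^{\#Y+g|Y|}\le\eps\beta\qquad\text{for all }\beta\ge|B|/g .
\]
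\end{defn}

\begin{lemma}\label{lem:cut}
Let $B$ be an $(\eps,g)$-barrier, and let $A,A'$ be non-empty, with arbitrary self-adjoint Hamiltonians inside them.
\begin{itemize}
\item[(i)] The ground state energies satisfy $|E_{ABA'}+E_B-E_{AB}-E_{BA'}|\le\eps$.
\item[(ii)] If $|B|/g\le\beta\le1/(10\eps)$, the reduced Gibbs states satisfy
\[\|\rho^{ABA'}_{A\cup A'}-\rho^{AB}_A\otimes\rho^{BA'}_{A'}\|_1\le C\beta\eps .\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:fact},
\begin{equation}\label{eq:cut}
\Tr_B(\emptyset)\Tr_{ABA'}(X)=\int(\exp_*\omega_B)(dY)\,\Tr_{AB\sqcup BA'}(XY).
\end{equation}
The same identity holds with the two systems interchanged and $-\omega_B$ in place of $\omega_B$. By \eqref{eq:holder}, the two products of partition functions differ by a factor of at most $e^{\beta\eps}$. Letting $\beta\to\infty$ gives (i). For (ii), let $X$ be an observable in $A\cup A'$ with $\|X\|\le1$. The terms with $Y\neq\emptyset$ in \eqref{eq:cut} contribute at most $(e^{\beta\eps}-1)\Tr_{AB\sqcup BA'}(\emptyset)$.
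\end{proof}

Next consider barriers in series,
\[
\Lambda=B_0D_1B_1\cdots D_MB_M,\qquad \tilde D_j=B_{j-1}D_jB_j,
\]
where $M\ge1$ and the $D_j$ are non-empty. Given an integer $T$, call a word \emph{short} if it has at most $T$ letters and its times lie in $[0,T]$. If $H_{\tilde D_j}$ has a simple ground state $\ip{\cdot}$, write $\ip{w;w'}=\ip{ww'}-\ip{w}\ip{w'}$ and define the \emph{transmission}
\begin{equation}\label{eq:Theta}
\Theta_T(\tilde D_j)=\sup_{w,w'}\int_\R|\ip{w;w'+t}|\,dt .
\end{equation}
The supremum is over short words $w$ at the first site and $w'$ at the last site of $D_j$.

\begin{prop}\label{prop:series}
There is an absolute constant $C_0$ such that the following holds whenever all $B_j$ are $(\eps,g)$-barriers.
\begin{itemize}
\item[(i)] If $\tau\ge C_0/g$, $C_0\tau\eps\le1$ and $\gap H_{\tilde D_j}\ge C_0/\tau$ for all $j$, then $\Lambda$ is a $(\tau^{-1}(C_0\tau\eps)^{M+1},1/\tau)$-barrier.
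\item[(ii)] Let $\eps$ be small, depending only on $g$. Let $T=\lceil\log^2\eps\rceil$ and $\theta\ge1$. If
\begin{equation}\label{eq:good}
\gap H_{\tilde D_j}>\eps^{1/8}\quad\text{and}\quad\Theta_T(\tilde D_j)<\theta
\end{equation}
for all $j$, then $\Lambda$ is a $(C(C\theta\eps)^{M-1},\eps^{1/4})$-barrier, with an absolute constant $C$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $\beta\ge|\Lambda|\tau$, and write $\omega_j=\omega_{B_j}$. Insert \eqref{eq:fact} for each $B_j$. Up to a constant factor, $Z_\Lambda=Z^-_{B_0}*Z^+_{B_M}*\Xi$, where
\[
\Xi=\int\prod_{j=0}^M(\exp_*\omega_j)(dw_j,dw_j')\ \prod_{j=1}^M\Tr_{\tilde D_j}(w'_{j-1}w_j)\ \delta_{(w_0,w_M')} .
\]
Hence $\omega_\Lambda$ is the part of $\log_*\Xi$ carried by pairs of non-empty words. We normalize each $H_{\tilde D_j}$ to have ground state energy zero. We expand the exponentials, and call each factor $\omega_j(dY)$ a \emph{vertex}.

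Divide the circle into $\lfloor\beta/\tau\rfloor\ge|\Lambda|$ equal slots, of length between $\tau$ and $2\tau$. A \emph{cell} is a slot in one of the rows $0,\dots,M+1$. Row $j$ represents $\tilde D_j$, while rows $0$ and $M+1$ carry the outer words. A vertex $Y$ of $\omega_j$ \emph{covers} the cells in rows $j$ and $j+1$ which meet its arc. There are at most $2|Y|/\tau+4$ of them. On each uncovered cell in rows $1,\dots,M$, write the semigroup as $P+Q$, where $P$ is the ground state projection and $\|Q\|\le e^{-C_0}$. Call a cell active if it is covered or carries $Q$. Since $P$ has rank one, the weight factorizes over the connected components of the set of active cells. So $\Xi$ is the partition function of a hard-core gas of connected sets of cells $X$, with activities $z(X)$ in our Banach algebra.

Fix a small absolute constant $\lambda>0$, and multiply each vertex by $R=(C_0\tau\eps)^{-1}\ge1$. If $C_0$ is large, then $\|Q\|\le\lambda$. Moreover, the vertices of $\omega_j$ whose arc starts in a given slot satisfy
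\[
R\int|\omega_j|(dY)\,e^{\#Y}\lambda^{-2|Y|/\tau-4}\le2R\tau\eps\lambda^{-4}\le1.
\]
A run of active cells contributes a matrix element of a product of contractions. A completely active row contributes a trace, and with it an extra factor of at most $2^{|\Lambda|}$, which is at most $2$ per cell. Therefore $\|z(X)\|\le(2e\lambda)^{|X|}$, even with absolute values taken term by term.

For small $\lambda$ the Koteck\'y-Preiss criterion \cite{KP,Ue} applies. It shows that $\log_*\Xi$ is an absolutely convergent sum over clusters $(X_1,\dots,X_n)$ of polymers, and that
\begin{equation}\label{eq:KP}
\sum_{\text{clusters containing a given cell}}\|\text{term}\|\;e^{5\sum_i|X_i|}\le1 .
\end{equation}
As this bound involves only the norms of the activities, it is valid in any commutative Banach algebra.

If some $\omega_j$ is replaced by zero, $\Xi$ factorizes into a left and a right part. So only terms with a vertex from every barrier contribute to $\omega_\Lambda$. Each of these was multiplied by at least $R^{M+1}$. Each contains one of the at most $\beta/\tau$ cells of row $0$, and its outer words have diameter at most $2\tau\sum_i|X_i|$. Thus \eqref{eq:KP} gives (i).

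(ii) Take $\tau=\eps^{-1/4}$. Then (i) applies, and $R^{-2}=C_0^2\eps^{3/2}$. Sort the terms of $\omega_\Lambda$ by the set $I$ of those $j\in\{1,\dots,M-1\}$ for which the term is linear in $\omega_j$. The other interior barriers occur with degree at least two. By \eqref{eq:KP}, $I=\emptyset$ contributes at most $\beta R^{-2M}\le\beta\eps^M$.

Let $I\neq\emptyset$. Setting $\omega_j=0$ for $j\in I$ cuts the system into independent pieces. The part of $\log_*\Xi$ which is linear in these $\omega_j$ is the integral of the joint cumulant of $|I|$ vertices. Each vertex is the product of two words in neighboring pieces. So the formula for cumulants of products \cite{LS} has a single term. It is the product of a normalized one-point function for each of the two end pieces and a truncated two-point function for each middle piece.

These functions are bounded by the expansion in (i). Treat an inserted word as one more vertex, with coefficient $\lambda$ to the power of the number of cells it covers, and extract the part of the logarithm which is linear in each inserted word. This changes the bound on $z(X)$ by at most a factor $e^2$, so \eqref{eq:KP} persists if $\lambda$ was chosen small enough. Consider a middle piece with words $w,w'$ whose arcs start at times differing by $t$. If it contains $k$ barriers, each with degree at least two, its two-point function is bounded by
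\begin{equation}\label{eq:piece}
CR^{-2k}e^{g(|w|+|w'|)/8}e^{-2|t|/\tau}.
\end{equation}
Likewise, an end piece with $k$ interior barriers is bounded in norm by $C\eps^ke^{g|w|/8}$. This includes a weight $e^{\ell/\tau}$, where $\ell$ is the diameter of $w$ together with the outer word.

We claim that the two-point function of each middle piece, integrated in absolute value against $e^{|t|/\tau}dt$, is at most
\begin{equation}\label{eq:piece2}
C\theta\eps^k\,e^{\#w+\#w'+g(|w|+|w'|)/4}.
\end{equation}
For $k\ge1$ this follows from \eqref{eq:piece}, since $\tau R^{-2k}\le\eps^k$. It also follows if $k=0$ and one of the words has more than $T$ letters or diameter more than $T$, since $\tau\le\min(e^T,e^{gT/8})$. What remains is the thermal truncated correlation of two short words in a single $\tilde D_j$. The letters leave an arc of length $\beta/4$ free. So this correlation differs from the ground state one by at most $C2^{|\Lambda|}e^{-\beta\tau^{-1/2}/4}\le Ce^{-\beta\tau^{-1/2}/8}$. The ground state correlation is at most $e^{-(|t|-T)\tau^{-1/2}}$ for $|t|\ge T$. Hence \eqref{eq:good} bounds the weighted integral by $e\theta+1$, which proves the claim.

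Now integrate over the vertices from left to right, using translation invariance. The weight $e^{\#Y+g|Y|}$ of a vertex absorbs the exponential factors from its two neighboring pieces, as well as $e^{|Y|/\tau}$. So each vertex gives a factor $\eps$, and the position of the first gives $\beta$. The total for $I$ is at most $C\beta(C\theta\eps)^{M-1}$. Summing over the $2^{M-1}$ sets $I$ proves (ii).
\end{proof}

\begin{cor}\label{cor:high}
There are $V\ge2$ and $g_0>0$, depending only on $U$, such that every interval $B$ on which $\nu_x-\mu\ge V$ is an $(e^{-|B|},g_0)$-barrier.
\end{cor}

\begin{proof}
The Dyson series of a single bond has the form \eqref{eq:fact}, with $B$ empty and $Z_B^\pm$ the unit. Its vertices are pairs of simultaneous letters, so a bond is an $(\eps,g)$-barrier with $\eps=e^2(2+U)$ and any $g$. Apply Proposition~\ref{prop:series}(i) with single sites as the $D_j$, with $\tau=e^{-1}(C_0\eps)^{-2}$, and with $V=C_0/\tau$.
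\end{proof}

\section{A transmission bound}\label{sec:trans}

A bound on $\Theta_T$ by the inverse gap would lose a power of the length. We need a bound with no such loss.

Fix a compact interval $J$ and constants $c_*,C_*>0$. Let $T$ be a large integer, let $m<T$, and let $e^{c_*\sqrt T}\le L\le e^{\sqrt T}$. Consider $\tilde D=[1,L]$ and $D=[m+1,L-m]$. We assume that the law of the potential is $T$-regular, that it is given by \eqref{eq:ass} on $D$, and that $|\nu_x|\le C_*$ on $\tilde D\setminus D$. Let $\mu$ be independent of the potential and uniform in $J$. In this section, ``with high probability'' means with joint probability $1-o(1)$ as $T\to\infty$, uniformly in $m$, $L$ and the law. Constants may depend on $U,p,J,c_*,C_*$.

\begin{thm}[Transmission Bound]\label{thm:trans}
With high probability, $\gap H_{\tilde D}>L^{-5}$ and $\Theta_T(\tilde D)<T^C$.
\end{thm}

Lemma~\ref{lem:ineq} applies only to step words at the ends of the chain. The main work is to show that, seen from a distance $T^C$, every short word at the site $m+1$ acts like a multiple of a left step word. For this we study the chain $A=[1,r]$, where $r\ge T^2$ is a power of $T$ to be chosen. Let $J'$ be the closed $1$-neighborhood of $J$, and let $N(\mu')$ be the smallest particle number of a ground state of $H_A$ at chemical potential $\mu'$.

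\subsection{Counting levels}

\begin{lemma}\label{lem:levels}
There is $C_1$ such that, uniformly in $\mu'\in J'$ and $r^{-1/C_1}\le\delta\le\frac14$, we have $N(\mu'+\delta)-N(\mu'-\delta)\ge\sqrt r$ with high probability.
\end{lemma}

\begin{proof}
Let $l=\lceil\log(64/\delta)\rceil$. Consider a site $x$ flanked on each side by $l$ sites with $\nu-\mu'\in[V+1,V+2]$. For chemical potentials within $\delta$ of $\mu'$, both flanks are $(e^{-l},g_0)$-barriers with ground state energy zero.

On these $2l+1$ sites, the lowest energy at $\mu'$ among states with at least one particle is continuous in $\nu_x$. It is non-positive for $\nu_x=\mu'$ and non-negative for $\nu_x=\mu'+2$. So it vanishes at some $\nu_*\in[\mu',\mu'+2]$. Call the pattern a \emph{trap} if $|\nu_x-\nu_*|\le\delta/8$.

For the ground state energy $E$ of any interval, put
\[
\mathcal S=2E(\mu')-E(\mu'+\delta)-E(\mu'-\delta),
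\]
which is non-negative by concavity. For a trap we have $E(\mu')\ge-\delta/8$, $E(\mu'+\delta)\le-7\delta/8$ and $E(\mu'-\delta)\le0$, so $\mathcal S\ge5\delta/8$.

Suppose that the interior of $A$ contains $n$ separated traps. Apply Lemma~\ref{lem:cut}(i) at their $2n$ flanks, and use $\mathcal S\ge0$ for the pieces between the traps. This gives $\mathcal S_A\ge n(5\delta/8-8e^{-l})\ge n\delta/2$. On the other hand, the variational principle gives $\mathcal S_A\le\delta(N(\mu'+\delta)-N(\mu'-\delta))$. Finally, a trap at a given place has probability at least $\delta^C$. If $C_1$ is large, there are therefore at least $2\sqrt r$ separated traps with high probability.
\end{proof}

\subsection{Comparison of words}
Let $w$ be a short word at the site $m+1$, of charge $q$. Let $w_q$ be the left step word of charge $q$ with times $1,\dots,|q|$; thus $w_0$ is empty. We introduce two more words $a_\pm$ of charge $q$ at the site $1$. For these, $\phi_0$ moves from $0$ to $\pm3T$ in unit steps at the times $-3T,\dots,-1$, and then moves monotonically to $-q$ in unit steps at the times $T+1,T+2,\dots$. All four words lie in the time window $[-3T,5T]$.

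By \emph{outer data} $\xi$ for a box $A\times[-S,S]$ we mean:
\begin{itemize}
\item the configurations in $A$ at the times $\pm S$;
\item the functions $\phi_r$ and $\phi_{r+1}$, that is, the jumps across the bond $(r,r+1)$ and the occupation of the site $r+1$;
\item possibly some letters $b,b^*$ at the site $1$ outside the window.
\end{itemize}
Heights are normalized by $\phi_0=0$ just before the window. We write $\xi\le\xi'$ if all the heights which they prescribe are so ordered. Let $Z(v,\xi)$ be the total weight of paths in the box with the word $v$ and outer data $\xi$, including the interaction across $(r,r+1)$.

Let $(a,a')$ be $(a_-,a_+)$, $(a_-,v)$ or $(v,a_+)$, where $v\in\{w,w_q\}$. Let $\xi\le\xi'$, and suppose that one of the two has constant $\phi_r$ and $\phi_{r+1}$. Then
\begin{equation}\label{eq:mono}
Z(a',\xi)\,Z(a,\xi')\le Z(a',\xi')\,Z(a,\xi).
\end{equation}
Indeed, consider a pair of paths contributing to the left-hand side. Segments touching the outer data have negative level. Segments touching a letter at the site $1$ inside the window have positive level, since $u_0\ge0$ there. On $[0,m+1]\times[0,T]$, where the letters of $w$ and all possible changes of level are located, we have $u\ge3T-2T>0$. So no cluster touches both the outer data and the words, and the switching principle gives \eqref{eq:mono}.

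In the rest of this subsection $\ip{\cdot}_N$ refers to the chain $A$. Take $\phi_r=\phi_{r+1}=N$ in \eqref{eq:mono}, with the particles packed to the left at the times $\pm S$, and let $S\to\infty$. We see that
\[
F_q(N)=\log\frac{\ip{a_+}_N}{\ip{a_-}_N}
\]
is non-decreasing for $5T\le N\le r-5T$.

\begin{lemma}\label{lem:finite}
There is $C_2$, independent of $r$, such that with high probability
\[
|F_q(N)|\le T^{C_2}\quad\text{and}\quad\ip{w}_N\le e^{T^{C_2}}\ip{w_q}_N
\]
for all short words $w$ at $m+1$, all chemical potentials in $J$, and all $N$ between $N(\min J')+T$ and $N(\max J')-T$. These $N$ lie in $[5T,r-5T]$.
\end{lemma}

\begin{proof}
Let $N(\min J')\le N\le N(\max J')$. By Lemma~\ref{lem:ineq}(i), $\Omega_N$ is a ground state of $H_A$ for some $\mu'\in J'$. Let $v$ be a word of charge zero with $O(T)$ letters and times in $(-7T,7T)$. Changing the chemical potential to $\mu'$ changes $\ip{v}_N$ by a factor $e^{O(T^2)}$, so we work at $\mu'$. Then $\ip{v}_N\le1$.

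Suppose in addition that $v$ consists of letters $b,b^*$ at the site $1$ at distinct integer times, and that it never changes the particle number by more than $4T$. We claim that
\begin{equation}\label{eq:lower}
\ip{v}_N\ge e^{-T^C}.
\end{equation}
Let $A_1=[1,T^2]$ and $A_2=A\setminus A_1$. Resetting a site to the empty state cannot lower the energy, so $(\nu_x-\mu')\ip{n_x}_N\le C$. Similarly $(\mu'-\nu_x)\ip{1-n_x}_N\le C$. With high probability, $\|H_{A_1}\|\le T^C$, and $A_1$ contains $10T$ sites of high potential and $10T$ sites of low potential at which these bounds force $\ip{n_x}_N\le\frac1{10}$ and $\ip{n_x}_N\ge\frac9{10}$, respectively. Let $P$ project onto the configurations with at least $5T$ particles and $5T$ holes in $A_1$. By Markov's inequality, $\|P\Omega_N\|^2\ge\frac12$. In particular $5T\le N\le r-5T$.

In the path expansion of $\ip{v}_N$ on $[-7T,7T]$, keep only the paths which have no jumps between $A_1$ and $A_2$, and which begin and end in the same such configuration of $A_1$. The interaction between $A_1$ and $A_2$ costs at most a factor $e^{-14UT}$. Within a sector, all matrix elements of $e^{-H_{A_1}}$ are at least $e^{-\|H_{A_1}\|}/(T^4)!$. So $A_1$ contributes at least $e^{-T^C}$, and
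\[
\ip{v}_N\ge e^{-T^C}\ip{P\Omega_N,e^{-14T(H_{A_2}-E_N)}P\Omega_N}.
\]
Since $P$ commutes with $H_{A_2}$ and $\|(H_{A_2}-E_N)\Omega_N\|\le\|H_A-H_{A_2}\|\le T^C$, Jensen's inequality gives \eqref{eq:lower}.

Now let $N$ be as in the lemma. A word of charge $q$ can be made neutral by adding a left step word of charge $-q$ just after the window, or just before it. With $\phi_r=N$, this gives neutral words in the sectors $N$ and $N+q$, respectively. One modification raises the outer data and the other lowers them. By \eqref{eq:mono}, for $v\in\{w,w_q,a_+\}$ the ratio $\ip{v}_N/\ip{a_-}_N$ lies between the corresponding ratios of neutral words. Hence it is at most $e^{T^C}$, and for $v=w_q$ and $v=a_+$ it is at least $e^{-T^C}$. The lemma follows.
\end{proof}

We now fix the parameters
\begin{equation}\label{eq:param}
\delta=T^{-C_2-2},\qquad k=T^{C_2+1},\qquad r=T^{C_3},\qquad s=r^{10}.
\end{equation}
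Here we may assume $C_2\ge1$, and the integer $C_3$ is so large that $\delta/4\ge r^{-1/C_1}$ and $\delta\sqrt r\ge100k$. Put $N_\pm=N(\mu\pm\delta)$. By \emph{the box} we mean $A\times[-s,s]$. Outer data for the box, without extra letters, are called \emph{tame} if $\phi_r$ and $\phi_{r+1}$ stay in $[N_-,N_+]$. Let $K$ be $H_{\tilde D}$ minus its ground state energy.

\begin{lemma}\label{lem:replace}
With high probability the following hold.
\begin{itemize}
\item[(i)] For each short word $w$ at $m+1$, of charge $q$, there is $c_w\in[0,e^{T^{C_2}}]$ such that for all tame $\xi$,
\[
C^{-1}c_wZ(w_q,\xi)\le Z(w,\xi)\le Cc_wZ(w_q,\xi).
\]
\item[(ii)] Let $v$ be a word in $\tilde D$ with at most $2T$ letters, let $[t_1,t_2]$ contain $[-s,s]$ and the times of $v$, and let $\Psi,\Psi'\ge0$ be unit vectors. The paths on which the number $N_A$ of particles in $A$ leaves $(N_-+T,N_+-T)$ during $[-s,s]$ contribute at most $e^{-k/2}$ to $\ip{\Psi',e^{-t_2K}[v]e^{t_1K}\Psi}$.
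\end{itemize}
\end{lemma}

If the box contains at most $T$ letters, the paths in (ii) include all those whose outer data are not tame.

\begin{proof}
(i) By Lemma~\ref{lem:levels}, applied near the two ends of $J'$, Lemma~\ref{lem:finite} covers $N(\mu')$ for all $\mu'$ within $\delta$ of $J$. Differences of $F_q$ do not depend on the chemical potential at which $F_q$ is computed. Since $F_q(N(\cdot))$ is monotone and bounded by $T^{C_2}$,
\[
\int_J\big[F_q(N(\mu+\delta))-F_q(N(\mu-\delta))\big]d\mu\le4\delta T^{C_2}=4T^{-2}.
\]
So with high probability
\begin{equation}\label{eq:cross}
F_q(N_+)-F_q(N_-)\le1\qquad\text{for all }|q|\le T.
\end{equation}

Let $\xi_\pm$ have $\phi_r=\phi_{r+1}=N_\pm$. At the times $\pm s$, pack the particles to the left for $\xi_+$ and to the right for $\xi_-$. Then $\xi_-\le\xi\le\xi_+$ for every tame $\xi$.

With high probability $\|H_A\|\le r^C$ and, by Lemma~\ref{lem:wegner}, every sector of $H_A$ has gap at least $r^{-6}$. By the eigenvalue equation, the values of $\Omega_N$ at configurations which differ by one jump have ratio at most $2\|H_A\|$. Any two configurations are connected by at most $r^2$ jumps, so $\min\Omega_N\ge e^{-r^3}$. As $sr^{-6}=r^4$, the vector $e^{-(s-5T)(H_A-E_N)}\eta$ equals $(1+o(1))\Omega_N(\eta)\Omega_N$ entry by entry. Hence \eqref{eq:limit} holds at $S=s$, uniformly in all the words considered.

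For $v\in\{w,w_q\}$ put $R_\pm(v)=Z(v,\xi_\pm)/Z(a_-,\xi_\pm)$. By \eqref{eq:mono} for the pair $(a_-,v)$,
\[
R_-(v)Z(a_-,\xi)\le Z(v,\xi)\le R_+(v)Z(a_-,\xi).
\]
By \eqref{eq:mono} for the pair $(v,a_+)$, together with \eqref{eq:cross},
\[
R_+(v)\le R_-(v)\,\frac{Z(a_+,\xi_+)Z(a_-,\xi_-)}{Z(a_+,\xi_-)Z(a_-,\xi_+)}\le3R_-(v).
\]
This proves (i) with $c_w=\ip{w}_{N_-}/\ip{w_q}_{N_-}$.

(ii) Let $W(N)\ge0$ be the lowest energy of $H_A$ in the sector $N$ minus its ground state energy. Since $N(\mu+\delta/2)$ is optimal at $\mu+\delta/2$, we have $W(N)\ge\frac\delta2(N-N(\mu+\delta/2))$. By Lemma~\ref{lem:levels}, $N_+-N(\mu+\delta/2)\ge\sqrt r$ with high probability. Thus $W(N)\ge k$ for $N\ge N_+-3T-k$. In the same way, $W(N)\ge k$ for $N\le N_-+3T+k$.

So each path in question has a unit time interval $[j,j+1]\subset[-s,s]$ in which either there are at least $k$ jumps across $(r,r+1)$, or $W(N_A)\ge k$ throughout. Multiplying the weight by $\exp(\#\text{jumps}+\int W(N_A)dt)$ in this interval amounts to replacing $K$ there by
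\[
K-W(N_A)-(e-1)(b_r^*b_{r+1}+b_{r+1}^*b_r).
\]
This operator is bounded below by $-C$, as one sees by removing the bond $(r,r+1)$. All other factors are contractions. Hence the contribution is at most $Cse^{-k}\le e^{-k/2}$.
\end{proof}

By symmetry, Lemma~\ref{lem:replace} also holds at the right end of $\tilde D$, and for boxes which are shifted or reflected in time.

\subsection{Proof of Theorem~\ref{thm:trans}}
The bound on the gap follows from Lemma~\ref{lem:wegner}. From now on $E_N$ and $\ip{\cdot}_N$ refer to $\tilde D$, and $N$ is the particle number of its ground state. Let $w,w'$ be short words at the sites $m+1$ and $L-m$. We may assume that their charges are $q$ and $-q$, since otherwise $\ip{w;w'+t}=0$. By the gap bound, $|t|\ge L^6$ contributes $o(1)$ to \eqref{eq:Theta}. For $|t|\le L^6$, errors of size $O(e^{-T})$ can be ignored. The exceptional events below do not depend on the choice of $w$ and $w'$.

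\medskip
\underline{Step 1}: \emph{Neutral words.} Let $q=0$. Put $f(\xi)=Z(w,\xi)/Z(\emptyset,\xi)$ for tame $\xi$, and $f=0$ otherwise. This is a function of the ground state path in $[1,r+1]\times[-s,s]$. Its mean is at most $\ip{w}_N\le1$, and tame data have probability at least $\frac12$. So Lemma~\ref{lem:replace}(i) gives $c_w\le C$, and hence $0\le f\le C$. Define $f'_t$ in the same way from $w'+t$. By Lemma~\ref{lem:replace}(ii),
\[
\ip{w;w'+t}=\Cov(f,f'_t)+O(e^{-T}).
\]
We apply \eqref{eq:cov} and \eqref{eq:conn} on $[-S,S]$, with fixed configurations of $N$ particles at both ends, and let $S\to\infty$.

Let $\mathcal T=r^{-1}\Z\cap[-s-1,s+1]$. Suppose that a cluster meets both regions but misses the grid $[1,2r]\times\mathcal T$. Then, between two consecutive times of $\mathcal T$, each of the $r-1$ bonds of $[r+1,2r]$ carries a jump or a mark. The number $n$ of jumps and marks on these bonds during a time $1/r$ satisfies $\mathbf Ee^{n}\le C$. For the marks this is clear, and for the jumps it holds because multiplying the hopping on these bonds by $e$ changes $K$ by $O(r)$ in norm. So the event has probability at most $Csre^{-r}\le e^{-T}$. The same applies at the right end.

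Let $\Phi=\sum_{x\le2r}\phi_x$, and let $\Phi'$ be its mirror image. In the sector $N$, $-\Phi'$ equals $\sum_{x\ge L-2r}\phi_x$ up to a constant. By \eqref{eq:cov}, the probability that a cluster meets both grids is at most
\[
2\sum_{t_1,t_2\in\mathcal T}\Cov(\Phi(t_1),-\Phi'(t+t_2)),
\]
and every term is non-negative. We integrate over $t\in\R$. The form $\int\Cov(\cdot(0),\cdot(t))dt$ is positive semidefinite, so the Cauchy-Schwarz inequality and Lemma~\ref{lem:wegner}(ii) bound each integral by $r^5$ with high probability. Thus neutral words contribute at most $C(rs)^2r^5\le s^3$ to \eqref{eq:Theta}.

\medskip
\underline{Step 2}: \emph{Charged words.} Let $q\ne0$. By mirror symmetry it suffices to integrate over $t\ge0$. Put $\cD=E_{N+q}-E_N>L^{-5}$, with $\cD=\infty$ if the sector $N+q$ is empty. If $\cD\ge1/s$, the bound $\ip{w;w'+t}\le\min(1,e^{-(t-T)\cD})$ suffices. So let $\cD<1/s$.

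Let $w'_{-q}$ be the mirror image of $w_{-q}$. We apply Lemma~\ref{lem:replace} at both ends, and then Lemma~\ref{lem:ineq}(ii) and \eqref{eq:shift}. This gives
\begin{align}
\ip{w;w'+t}&\le Cc_wc_{w'}\ip{w_q\,(w'_{-q}+t)}_N+O(e^{-T})\notag\\
&\le Ce^{-t\cD}\cdot c_w\ip{w_q}_N\cdot c_{w'}\ip{\overline{w'_{-q}}}_N+O(e^{-T}).\label{eq:charged}
\end{align}
We show in Step 3 that, with high probability,
\begin{equation}\label{eq:Z}
c_w^2\ip{w_q}_N^2\le Cs^3\cD .
\end{equation}
The word $\overline{w'_{-q}}$ is a right step word of charge $q$, and the same proof bounds the square of the last factor in \eqref{eq:charged}. Then the integral of \eqref{eq:charged} is at most $Cs^3$. As $s$ is a fixed power of $T$, this proves the theorem.

\medskip
\underline{Step 3}: \emph{Proof of \eqref{eq:Z}.} Let $v=w_q+2s$ and $G(N')=\ip{v\bar v}_{N'}$. By \eqref{eq:shift} and Lemma~\ref{lem:ineq}(iii),
\begin{equation}\label{eq:GG}
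\ip{w_q}_N^2\le\ip{v}_N^2\le G(N+q)-G(N).
\end{equation}
Since $s\cD<1$, any neutral word with times in $[-3s,3s]$ has expectation at most $e^6$ in the state $\Omega_{N+q}$. In particular $G(N+q)\le e^6$. Now use Lemma~\ref{lem:replace} in the boxes centered at $\pm2s$ to replace $v$ and $\bar v$ by $w+2s$ and its reflection. This gives
\begin{equation}\label{eq:back}
c_w^2\,G(N+q)\le C+Cc_w^2e^{-k/2}\le C .
\end{equation}

If $G(N+q)\le e^{-k}$, then \eqref{eq:Z} follows at once from \eqref{eq:GG}. Suppose not. Let $\psi(N')$ be $\log G(N')$, computed at a fixed chemical potential in $J$ and truncated to $[-s^2,s^2]$. The change of chemical potential shifts $\log G$ by $O(sT)$, independently of $N'$. So the value at $N+q$ lies well inside the truncation interval, and
\begin{equation}\label{eq:psi}
1-\frac{G(N)}{G(N+q)}\le\psi(N+q)-\psi(N).
\end{equation}
By Lemma~\ref{lem:ineq}(iii), the increments $\psi(N'+q)-\psi(N')$ are non-negative. Their sum over $N'$ is at most $2Ts^2$. On the interval of values of $\mu$ on which $N$ has a given value, $\cD$ is an affine function of $\mu$ with slope $-q$. Therefore
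\[
\int_J\frac{\psi(N+q)-\psi(N)}{\cD}\,1_{\{L^{-5}<\cD<1\}}\,d\mu\le2Ts^2\cdot5\log L\le10T^2s^2 .
\]
With high probability the integrand is thus at most $s^3$, for all $0<|q|\le T$. Together with \eqref{eq:GG}, \eqref{eq:back} and \eqref{eq:psi}, this gives \eqref{eq:Z}. \qed

\section{Localization}\label{sec:loc}

\subsection{Strong barriers are frequent}
For $\alpha>0$, let $\cO_\alpha$ be the set of $\mu$ for which there are $g,\delta,C>0$ with the following property. For arbitrarily small $\eps$ there are $m\le C\log(1/\eps)$ and a Borel set $\cE\subset[-C,C]^m$ such that
\begin{itemize}
\item $\PP((\nu_1,\dots,\nu_m)\in\cE)\ge\eps^\alpha$, and
\item every potential within sup-distance $\delta$ of $\cE$ makes $[1,m]$ an $(\eps,g)$-barrier at $\mu$.
\end{itemize}
The sets $\cO_\alpha$ are open and increase with $\alpha$. Their union is $\R$, by Corollary~\ref{cor:high} with $\cE=[\mu+V+1,\mu+V+2]^m$.

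\begin{thm}[Initial Length Scale Estimate]\label{thm:initial}
For every $\alpha>0$, the complement of $\cO_\alpha$ has Lebesgue measure zero.
\end{thm}

\begin{proof}
Let $c=\min(\alpha/2,1/50)$. It suffices to show that $\cO_\alpha\setminus\cO_{\alpha-c/2}$ is a null set, since finitely many such steps lead from any exponent to below any other. Let $\mu_0\in\cO_\alpha$, with constants $g,\delta,C$, and let $J=[\mu_0-\delta/4,\mu_0+\delta/4]$. Take $\eps$ small, with corresponding $m$ and $\cE$, and put $T=\lceil\log^2\eps\rceil$.

Let $\pi$ be the law of $\nu+y$, where $\nu$ is conditioned on $\cE$ and $y$ is independent and uniform in $[-1/T,1/T]^m$. It is $T$-regular. For $\mu\in J$, all potentials within $\delta/2$ of its support give $(\eps,g)$-barriers. Since $\log p$ is locally Lipschitz and $m/T\to0$, we have $\pi\le2\eps^{-\alpha}\PP$ on $\R^m$. Hence
\[
\PP=\lambda\pi+(1-\lambda)\pi',\qquad\lambda=\eps^\alpha/2,
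\]
for a probability measure $\pi'$ within total variation distance $2\lambda$ of $\PP$. So the potential can be generated as follows. Cut the line into blocks of length $m$, select each block independently with probability $\lambda$, and sample the selected blocks from $\pi$ and the others from $\pi'$.

Let $n_0=\lceil\eps^{-c}\rceil$, so that $n_0\lambda\to0$. For $n_0<n\le2n_0$, let $\tilde D$ consist of $n$ unselected blocks between two selected ones. Its length $L$ is at most $\eps^{-1/40}$, so $L^{-5}\ge\eps^{1/8}$. Its law is within $o(1)$ of a law to which Theorem~\ref{thm:trans} applies. Put $\theta=T^C$, with $C$ from that theorem. By Markov's inequality, for all $\mu\in J$ outside a set of measure $o(1)$, at least half of the values of $n$ are \emph{admissible}, in the sense that \eqref{eq:good} fails with probability less than $\frac1{10}$. Fix such a $\mu$.

Condition \eqref{eq:good} is open in the potential. Indeed, near a potential with positive gap the correlations in \eqref{eq:Theta} are continuous, uniformly over short words and bounded $t$, and they decay at a uniform exponential rate. For each admissible $n$ we can therefore choose a compact set $\mathcal K_n$ of probability at least $\frac9{10}$, contained in the support of the law, such that \eqref{eq:good} holds within a distance $\delta'\in(0,\delta/2)$ of $\mathcal K_n$. We take the same $\delta'$ for the finitely many $n$.

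Let $n_1,\dots,n_M$ be admissible. Consider the event that the chain begins with $M+1$ selected blocks, separated by $n_1,\dots,n_M$ unselected ones, and that the potential on each $\tilde D_j$ lies in $\mathcal K_{n_j}$. Given the selection, each of the last $M$ conditions is independent of all but its two neighbors, and fails with probability at most $\frac1{10}<\frac13(\frac23)^2$. By the Lov\'asz local lemma \cite{AS}, they all hold with probability at least $(2/3)^M$. So the event has probability at least
\[
\lambda^{M+1}(1-\lambda)^{2n_0M}(2/3)^M\ge\lambda(\lambda/2)^M .
\]
Different sequences with the same sum give disjoint events, and some sum is shared by at least $(n_0/2)^M/(n_0M)$ sequences. We obtain a set $\cE_M$ of potentials, on an interval of length $O(M)$ and bounded uniformly in $M$, with
\[
\PP(\cE_M)\ge\frac{\lambda}{n_0M}\Big(\frac{\lambda n_0}4\Big)^M .
\]
By Proposition~\ref{prop:series}(ii), every potential within $\delta'$ of $\cE_M$ gives an $(\eps_M,\eps^{1/4})$-barrier, where $\eps_M=C(C\theta\eps)^{M-1}$. Finally,
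\[
\limsup_{M\to\infty}\frac{\log\PP(\cE_M)}{\log\eps_M}\le\frac{\log(\lambda n_0/4)}{\log(C\theta\eps)},
\]
and the right-hand side tends to $\alpha-c$ as $\eps\to0$, because $\theta$ is only a power of $\log(1/\eps)$. So $\mu\in\cO_{\alpha-c/2}$ if $\eps$ was small enough. Letting $\eps\to0$ shows that $J\setminus\cO_{\alpha-c/2}$ is a null set.
\end{proof}

\subsection{Multiscale analysis}

\begin{prop}\label{prop:msa}
For every $\zeta\in(0,1)$ there is $\alpha>0$ such that the following holds for $\mu\in\cO_\alpha$, with constants depending on $\mu$. For all large $L$, with probability at least $1-e^{-cL^\zeta}$, the interval $[1,L]$ contains an $(e^{-cL},e^{-CL^\zeta})$-barrier.
\end{prop}

\begin{proof}
Let $n_1$ be large, depending only on $\zeta$, and let $\alpha=1/(3n_1)$. Take a small $\eps$ from the definition of $\cO_\alpha$, and put $L_0=\lceil\eps^{-2\alpha}\rceil$ and $a=\log L_0$. We show by induction on $n$ that, with probability at least $1-e^{-an^\zeta}$, the interval $[1,nL_0]$ contains an $(e^{-a\gamma_nn},e^{-10an^\zeta})$-barrier, where $\gamma_n\ge\frac12$.

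For $n\le n_1$ this holds with $\gamma_n=1$ if $\eps$ is small. Indeed, $\eps\le L_0^{-n_1}$, and the probability that $[1,L_0]$ contains no copy of $\cE$ is at most $\exp(-\eps^\alpha\lfloor L_0/m\rfloor)\le L_0^{-n_1}$.

For $n>n_1$ put
\[
k=\lceil n^{(1+\zeta)/2}\rceil,\qquad M=\lfloor n/(k+1)\rfloor,\qquad b=\lceil4(n/k)^\zeta\rceil,\qquad\tau=e^{10an^\zeta}.
\]
Choose $M$ separated subintervals of length $kL_0$. The probability that the statement at scale $k$ fails in $b$ or more of them is at most $(Me^{-ak^\zeta})^b\le e^{-2an^\zeta}$. By Lemma~\ref{lem:wegner}, the probability that some subinterval of $[1,nL_0]$ has gap less than $C_0/\tau$ is at most $C(nL_0)^6/\tau\le e^{-2an^\zeta}$. Outside these two events, Proposition~\ref{prop:series}(i) gives a barrier with parameters $(C_0\tau e^{-a\gamma_kk})^{M-b}$ and $1/\tau$. So we may take $\gamma_n=\gamma_k(1-n^{-c})$, with $c>0$ depending only on $\zeta$. The product of these factors along $n,k,\dots$ is at least $\frac12$ if $n_1$ is large.
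\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose $\zeta'\in(\zeta,1)$, and let $\mu$ lie in the set $\cO_\alpha$ which Proposition~\ref{prop:msa} provides for $\zeta'$. By Theorem~\ref{thm:initial}, this excludes only a closed null set. We may assume that $x=0$, that $\ell$ is large, and that $0,\ell\in\Lambda$.

Let $\mathcal A_\ell$ be the event that, for all integers $R\ge\ell$,
\begin{itemize}
\item each interval of length $\lfloor R/4\rfloor$ in $[-2R,2R]$ contains an $(e^{-2cR},e^{-CR^{\zeta'}})$-barrier, and
\item each subinterval of $[-2R,2R]$, with or without either boundary field, has gap at least $e^{-R^{\zeta'}}$.
\end{itemize}
For suitable constants, Proposition~\ref{prop:msa} and Lemma~\ref{lem:wegner} give $\PP(\mathcal A_\ell)\ge1-Ce^{-\ell^\zeta}$. On $\mathcal A_\ell$, the Gibbs states of all these subintervals at $\beta=e^{cR}$ are within $e^{-cR}$ of their ground states in trace norm. So Lemma~\ref{lem:cut}(ii) holds for their ground states, with error $Ce^{-cR}$.

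Put $\Lambda_j=\Lambda\cap[-2^j\ell,2^j\ell]$ for $j\ge1$. A barrier inside $(0,\ell)$ shows that, for $\Lambda_1$, the state $\rho_{-+}$ is within $Ce^{-c\ell}$ of a product state.

We pass from $\Lambda_j$ to $\Lambda_{j+1}$ by extending first to the right and then to the left. Let $R=2^j\ell$. If the right extension is non-trivial, choose a barrier $B$ inside $(R/2,R)$, and let $A$ be the part of $\Lambda_j$ to its left. Both before and after the extension, the reduced ground state on $A$ is within $Ce^{-cR}$ of that of the chain $AB$. By Uhlmann's theorem \cite{Uh}, two unit vectors whose reduced states on $A$ differ by $\eta$ in trace norm agree, up to an error $\sqrt\eta$, after an isometry acting on the complement of $A$. Here this isometry acts only on sites in $[\ell,\infty)$, so it maps product states of the two half-lines to product states. The left extension is treated in the same way.

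The errors sum to at most $Ce^{-c\ell}$. Hence, for $\Lambda$ itself, $\rho_{-+}$ is that close to a product state. It is then within three times that distance of $\rho_-\otimes\rho_+$. This proves \eqref{eq:trace}, and with it \eqref{eq:main}. \qed

\section{Area law and absence of superfluidity}\label{sec:disc}

We conclude with further properties which are expected of the localized phase. Let $S_\Lambda(x)$ be the von Neumann entropy of the ground state of \eqref{eq:XXZ} restricted to $\Lambda\cap(-\infty,x]$. Let $E_L(\vartheta)$ be the ground state energy of the chain on a ring of $L$ sites, with the hopping terms on the bond $(L,1)$ multiplied by $e^{\pm i\vartheta}$. In a superfluid its variation with $\vartheta$ is of order $1/L$, and the coefficient is the spin stiffness.

\begin{thm}\label{thm:cons}
For $\Delta$, $\zeta$ and $h$ as in Theorem~\ref{thm:main}, the following hold.
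\begin{itemize}
\item[(i)] Almost surely, $\ip{X}_\Lambda$ converges as $\Lambda\uparrow\Z$ for every local observable $X$, and the limit state has exponentially decaying correlations.
\item[(ii)] $\E\big(\sup_\Lambda S_\Lambda(x)\big)<\infty$.
\item[(iii)] With probability at least $1-Ce^{-L^\zeta}$, we have $\sup_\vartheta|E_L(\vartheta)-E_L(0)|\le Ce^{-cL}$.
\end{itemize}
\end{thm}

\begin{proof}
(i) The extension argument in the proof of Theorem~\ref{thm:main} shows the following. On $\mathcal A_\ell$, and for $\Lambda\supset[-2\ell,2\ell]$, the reduced ground state on $[-\ell,\ell]$ is within $Ce^{-c\ell}$ of that of $[-2\ell,2\ell]$. Almost surely $\mathcal A_\ell$ holds for all large $\ell$. So the limit exists, and it inherits \eqref{eq:main}.

(ii) Take $x=0$. The events $\mathcal A_\ell$ increase, and the first index $\ell_0$ at which they hold has finite mean. The state $\rho_{-+}$ has rank at most $2^\ell$, since the ground state is pure. By \eqref{eq:trace}, for $\ell\ge\ell_0$ the $2^\ell$ largest eigenvalues of $\rho_-\otimes\rho_+$ sum to at least $1-Ce^{-\gamma\ell}$. The same then holds for $\rho_-$. Grouping the eigenvalues of $\rho_-$ dyadically gives $S_\Lambda(0)\le C(\ell_0+1)$.

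(iii) By Proposition~\ref{prop:msa}, with the stated probability $[2,L-1]$ contains a barrier $B$ with $\eps=e^{-cL}$. Let $D$ be the rest of the ring. The proof of Lemma~\ref{lem:cut}(i) shows that the ground state energy of the lattice gas on the ring is within $\eps$ of $E_{BDB}-E_B$. In the open chain $BDB$, the phase $\vartheta$ can be removed by a gauge transformation.
\end{proof}

Several questions remain. The average over $h$ was used twice in Section~\ref{sec:trans}, for \eqref{eq:cross} and for \eqref{eq:Z}. We expect the exceptional set to be empty, but we have not proved localization at any prescribed value such as $h=0$. The unbounded support of $p$ supplies the first barriers in Corollary~\ref{cor:high}, and it enters Lemmas~\ref{lem:levels} and \ref{lem:finite}. Weak bounded fields, and singular distributions like those allowed in \cite{CS}, would need another starting point. The prediction of \cite{GS,DF} also extends to moderately attractive interactions, where the cluster representation of Section~\ref{sec:lines} is lost. Finally, our methods rest on positivity in imaginary time. They say nothing about real-time dynamics or about states of positive energy density, where localization is not expected at weak disorder and strong interaction.

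\end{document}
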